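\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\hg}{\widehat g_n}
\newcommand{\supp}{\operatorname{supp}}

\title{The Gap Problem for $k$-Monotone Densities\\ with an Application to the Mixing Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum likelihood and least squares estimators of a $k$-monotone density are splines with random knots. Their local behavior depends on how far apart these knots can be. For $k\ge3$, Balabdaoui and Wellner (2007a) reduced this ``gap problem'' to a conjecture on Hermite interpolation, which was later found to be false. We solve the gap problem for every $k$. Our argument splits the dual function of the estimator into its projection onto the polynomials and an orthogonal residual, and this allows us to pass an error bound from each scale to the next finer one. We show that the gaps are $O_P(n^{-1/(2k+1)})$ and that the $j$-th derivative of either estimator converges at the minimax rate $n^{-(k-j)/(2k+1)}$. We derive the joint limit distribution and prove existence and uniqueness of the limit process. We also obtain faster rates at flat points, uniform rates, a Kiefer--Wolfowitz theorem and the limit law of the estimated mixing distribution.
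\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent observations from a density $g_0$ on $(0,\infty)$, with distribution function $G_0$ and empirical distribution function $\Gn$. Fix an integer $k\ge2$. A function $g$ is \emph{$k$-monotone} if $(-1)^jg^{(j)}$ is nonnegative, nonincreasing and convex for $j=0,\dots,k-2$. By Williamson (1956), an integrable $g$ is $k$-monotone if and only if
\begin{equation}\label{mix}
g(x)=\int e_t(x)\,\mu(dt),\qquad e_t(x)=\frac{(t-x)_+^{k-1}}{(k-1)!},
\end{equation}
for a nonnegative measure $\mu$ on $(0,\infty)$, namely $\mu=(-1)^kg^{(k)}$. Thus a $k$-monotone density is a scale mixture of $\mathit{Beta}(1,k)$ densities, with mixing distribution $F(dt)=t^k\mu(dt)/k!$. These classes lie between the decreasing densities and the mixtures of exponentials.

Assume that $g_0$ is $k$-monotone. Two estimators require no tuning parameter. The maximum likelihood estimator (MLE) maximizes $\int\log g\,d\Gn$ over the $k$-monotone densities. The least squares estimator (LSE) minimizes $\frac12\int g^2-\int g\,d\Gn$ over the $k$-monotone functions in $L^1\cap L^2$. We write $\hg$ for either one. Its measure $\widehat\mu_n$ in \eqref{mix} has finitely many atoms, called \emph{knots}. Balabdaoui and Wellner (2010) prove consistency and show that the $j$-th derivative at a point cannot be estimated faster than $n^{-(k-j)/(2k+1)}$ in the local minimax sense. Gao and Wellner (2009) obtain the Hellinger rate $n^{-k/(2k+1)}$ for the MLE when $g_0$ is bounded and compactly supported.

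Global rates do not describe the estimator at a given point $x_0$. This leaves two questions.
\begin{itemize}
\item Q1: Is the distance between successive knots around $x_0$ of order $n^{-1/(2k+1)}$, and does $\hg$ attain the pointwise minimax rates?
\item Q2: Does the rescaled error at $x_0$ have a limit distribution, and which conditions determine the limit process?
\end{itemize}

Concerning Q1: The answer is yes for decreasing densities (Prakasa Rao, 1969) and for $k=2$ (Groeneboom, Jongbloed and Wellner, 2001b, building on Mammen, 1991). For $k=2$, the optimality conditions at two neighboring knots determine the estimator between them. For $k\ge3$ they do not. Balabdaoui and Wellner (2007a) therefore use $2k-2$ successive knots. They answer Q1 conditionally on the conjecture that the error of a certain Hermite spline interpolation is bounded uniformly in the knots. Balabdaoui, Foucart and Wellner (2013) show that this conjecture is false and suggest how the proofs might be rebuilt. We know of no unconditional solution for $k\ge3$.

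Concerning Q2: For $k=2$ the limit is given by the ``invelope'' of integrated Brownian motion (Groeneboom, Jongbloed and Wellner, 2001a,b). Balabdaoui and Wellner (2007a) introduce its analogue $H_k$ and state the limit theorem for general $k$, with the constants given below. Their proof relies on the gap bound, and hence on the refuted conjecture.

We answer both questions without interpolating at the knots. One step, Lemma~\ref{l:proj}, is presented in terms of the effect decomposition of Bach and Klein (2024). In additive regression, they define the linear effect of a function as its projection onto the linear functions under the design measure, and the nonlinear effect as the residual. They show that orthogonality is what allows the two parts to be treated separately. We apply an analogous decomposition, with polynomials of degree less than $k$, to the \emph{dual function} $D$ that certifies optimality of $\hg$. The residual part of $D$ is bounded by the estimation error. The polynomial part is bounded by the mass of $D$, and the optimality conditions force this mass to be of the order of the \emph{squared} error. The resulting gain can be iterated from a fixed neighborhood of $x_0$ down to the scale $n^{-1/(2k+1)}$. The cutoff argument and the iteration over scales are adapted from Caccioppoli's inequality and $\varepsilon$-regularity proofs for elliptic equations (see Giaquinta, 1983).

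Our results hold for all $k\ge2$ and for both estimators:
\begin{itemize}
\item We solve the gap problem and prove the pointwise minimax rates, together with faster rates at points where $g_0^{(k)}$ vanishes like a power.
\item We prove that $H_k$ exists and is unique under a growth condition at infinity.
\item We prove the limit theorem stated by Balabdaoui and Wellner (2007a), and show that the MLE and the LSE agree to first order.
\item We derive uniform rates, a Kiefer--Wolfowitz theorem and the limit law of the estimated mixing distribution.
\end{itemize}

Section~\ref{s:proj} introduces the decomposition and a deterministic estimate on which everything else rests. Section~\ref{s:gap} answers Q1 and Section~\ref{s:lim} answers Q2. Section~\ref{s:app} treats the mixing distribution, and Section~\ref{s:disc} closes with a discussion. All proofs are in the appendices.

\section{Local Estimates Based on Projections}\label{s:proj}

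Throughout, $c$ and $C$ denote positive constants that may change from line to line. Derivatives of order $k-1$ are right derivatives, and derivatives of order $k$ are understood as distributions.

\begin{definition}[Effect decomposition]\label{d:dec}
Let $\alpha\ge0$ and let $Q\subset[-1,1]$ be an interval. Denote by $\Pi_Q$ the orthogonal projection in $L^2(Q,|t|^\alpha dt)$ onto the polynomials of degree less than $k$. We call $\Pi_Qv$ the \emph{polynomial effect} of $v$ on $Q$ and $v-\Pi_Qv$ its \emph{residual effect}.
\end{definition}

The weight $|t|^\alpha$ will describe the true mixing measure near $x_0$. The standard case is $\alpha=0$. Put $I=(-1,1)$, $B=[-3/4,3/4]$ and $|v|_Q=\sum_{j<k}\|v^{(j)}\|_{L^2(Q)}$.

\begin{lemma}[Separate control of the two effects]\label{l:proj}
For every $\theta>0$ there are constants $C=C(k,\alpha)$ and $C_\theta=C(k,\alpha,\theta)$ such that all $v$ in the Sobolev space $W^{k,2}(I)$ satisfy
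\begin{align}
|v|_I&\le C\|v^{(k)}\|_{L^2(I)}+C\int_B|v|\,|t|^\alpha dt,\label{p1}\\
|v|_B&\le\theta\|v^{(k)}\|_{L^2(I)}+C_\theta\int_B|v|\,|t|^\alpha dt.\label{p2}
\end{align}
\end{lemma}

See Appendix A.1 for the proof.

\begin{remark}
Inequalities of this type are classical (cf.\ Nash, 1958). Orthogonality enters the proof twice. The coefficients of the polynomial effect are integrals against the weight, so the weighted mass bounds them. The residual effect has at least $k$ zeros, like the nonpolynomial basis functions of Demmler and Reinsch (1975), so its $k$-th derivative bounds it whatever the weight is.
\end{remark}

\subsection{The dual function}

We use two published facts from Balabdaoui and Wellner (2010). First, both estimators exist and have finitely many knots. Second, for every $x_1>0$,
\begin{equation}\label{cons}
\sup_{x\ge x_1}|\hg(x)-g_0(x)|\to0\quad\text{almost surely}.
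\end{equation}
For the LSE, \eqref{cons} is proved under the condition $\int x^{-1/2}g_0(x)\,dx<\infty$, which we assume whenever the LSE is considered.

The dual function is the derivative of the criterion in the direction $e_t$:
\begin{equation}\label{dual}
D(t)=\int e_t\,(\hg\,dx-d\Gn)\quad\text{(LSE)},\qquad
D(t)=\int e_t\,\Big(dx-\frac{d\Gn}{\hg}\Big)\quad\text{(MLE)}.
\end{equation}
The next definition isolates the properties that we need.

\begin{definition}[Dual pair]\label{d:pair}
Let $\kappa\ge0$, $a>0$ and $N$ be locally bounded measurable functions on an open interval. Two continuous functions $(u,D)$ form a \emph{dual pair} for $(\kappa,a,N)$ if
\begin{enumerate}[(D1)]
\item $(-1)^ku^{(k)}=\mu-\kappa\,dx$ for a nonnegative Radon measure $\mu$;
\item $D\ge0$, and $D=0$ on $\supp\mu$;
\item $D^{(k)}=au-N'$.
\end{enumerate}
\end{definition}

For our estimators, $u=\hg-g_0$ is the error, $\kappa=(-1)^kg_0^{(k)}$ and $\mu=\widehat\mu_n$. The weight is $a=1$ for the LSE and $a=1/\hg$ for the MLE, and the noise is given by $dN=a\,d(\Gn-G_0)$. We verify this in Appendix B.1.

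\subsection{Passing from coarse to fine scales}

The following result is deterministic. It says that an error which is small at one scale stays small at all finer scales, until the noise becomes comparable to the signal.

\begin{theorem}[Propagation across scales]\label{t:det}
Fix $\alpha\ge0$ and $A\ge1$, and put $\beta=k+\alpha$. There are $\varepsilon_0\in(0,1]$ and $C$, depending only on $(k,\alpha,A)$, with the following property. Let $(u,D)$ be a dual pair on $(x-R,x+R)$ with
\[
A^{-1}\le a\le A,\qquad A^{-1}|y-x|^\alpha\le\kappa(y)\le A|y-x|^\alpha .
\]
Let $0<\varepsilon\le\varepsilon_0$ and $m\ge0$. Suppose that $\|u\|_{L^2(x-R,x+R)}\le\varepsilon R^{\beta+1/2}$ and
\begin{equation}\label{noise}
\sup_{|y-x|<r}|N(y)-N(x)|\le\varepsilon^3r^{\beta+1}\qquad\text{for }r=R,\ R/2,\ \dots,\ 2^{-m}R.
\end{equation}
Then, for each of these $r$:
\begin{enumerate}[i)]
\item $\|u\|_{L^2(x-r,x+r)}\le\varepsilon r^{\beta+1/2}$;
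\item $|u^{(j)}|\le Cr^{\beta-j}$ and $|D^{(j)}|\le Cr^{\beta+k-j}$ almost everywhere on $(x-\frac34r,x+\frac34r)$, for $0\le j<k$;
\item $\mu$ has positive mass in both $(x-r,x-r/2)$ and $(x+r/2,x+r)$.
\end{enumerate}
\end{theorem}

The proof is given in Appendix A.3. The constants do not depend on the number or the position of the knots, which may cluster arbitrarily.

\section{The Gap Problem and Pointwise Rates}\label{s:gap}

Consistency supplies the initial bound in Theorem~\ref{t:det}. The empirical process oscillates by about $\sqrt{r/n}$ on an interval of length $r$, so \eqref{noise} holds down to $r\asymp n^{-1/(2\beta+1)}$. This answers Q1.

\begin{theorem}[Gaps and rates]\label{t:gap}
Let $x_0>0$ and $\alpha\ge0$. Suppose that near $x_0$ the measure $(-1)^kg_0^{(k)}$ has a density $\kappa$ which lies between two positive multiples of $|x-x_0|^\alpha$. Put $\beta=k+\alpha$ and $\delta_n=n^{-1/(2\beta+1)}$. There are constants $c,C$ and a sequence $p_n\to0$ such that, for $1\le M\le c/\delta_n$, the following hold with probability at least $1-C\exp(-cM^{2\beta+1})-p_n$:
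\begin{enumerate}[i)]
\item $\hg$ has a knot in each of $(x_0-4M\delta_n,\,x_0-M\delta_n)$ and $(x_0+M\delta_n,\,x_0+4M\delta_n)$;
\item $|\hg^{(j)}(x)-g_0^{(j)}(x)|\le C(M\delta_n)^{\beta-j}$ for all $|x-x_0|\le M\delta_n$ and $0\le j<k$.
\end{enumerate}
\end{theorem}

See Appendix B.3 for the proof.

\begin{remark}
Take $\alpha=0$ and apply i) with $M,4M,16M,\dots$. For every fixed $l$, the $l$-th knot on either side of $x_0$ is then at distance $O_P(n^{-1/(2k+1)})$. This is the bound sought by Balabdaoui and Wellner (2007a). Part ii) matches the lower bounds of Balabdaoui and Wellner (2010). For $\alpha>0$ the estimators adapt to the flatness of $g_0$ and converge at the faster rate $n^{-(\beta-j)/(2\beta+1)}$. Adaptation of this kind is known for convex regression (Ghosal and Sen, 2017).
\end{remark}

\section{Limit Theory}\label{s:lim}

\subsection{The limit process}

Let $W$ be a standard two-sided Brownian motion with $W(0)=0$, and put
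\[
Y_k(t)=\int_0^t\frac{(t-s)^{k-2}}{(k-2)!}\,W(s)\,ds+(-1)^k\frac{k!}{(2k)!}\,t^{2k}.
\]

\begin{theorem}[Existence and uniqueness]\label{t:H}
Almost surely there is exactly one function $H_k\in C^{2k-2}(\R)$ such that
\begin{enumerate}[(a)]
\item $H_k\ge Y_k$;
\item $(-1)^kH_k^{(2k-2)}$ is convex;
\item $H_k=Y_k$ on the support of the measure $(-1)^kH_k^{(2k)}$;
\item $H_k^{(k)}(t)-(-t)^k=o(|t|^k)$ as $|t|\to\infty$.
\end{enumerate}
It is a measurable function of $W$, and the process $H_k^{(k)}(t)-(-t)^k$ is stationary. Almost surely, $H_k^{(2k-2)}$ is differentiable at $0$.
\end{theorem}

The proof is given in Appendix C.

\begin{remark}
Up to the sign convention for odd $k$, conditions (a)--(c) are those of Balabdaoui and Wellner (2007a). Some condition at infinity is necessary. For odd $k$ the path $Y_k$ is bounded above, so every large constant satisfies (a)--(c).
\end{remark}

\subsection{The limit distribution}

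\begin{theorem}[Limit law]\label{t:lim}
Suppose that $g_0$ is $k$ times continuously differentiable near $x_0>0$ and that $b=(-1)^kg_0^{(k)}(x_0)/k!>0$. Put $c_j=\{g_0(x_0)^{k-j}\,b^{2j+1}\}^{1/(2k+1)}$. Then, for both the MLE and the LSE,
\[
\Big(n^{\frac{k-j}{2k+1}}\big\{\hg^{(j)}(x_0)-g_0^{(j)}(x_0)\big\}\Big)_{j=0}^{k-1}
\ \xrightarrow{d}\ \Big(c_j\,H_k^{(k+j)}(0)\Big)_{j=0}^{k-1}.
\]
The difference between the left-hand sides for the two estimators tends to zero in probability.
\end{theorem}

Appendix C proves this result together with Theorem~\ref{t:H}.

\section{Application to the Mixing Distribution}\label{s:app}

In a mixture model the object of interest is often the mixing distribution $F_0$ of $g_0$. Let $\widehat F_n(x)=\int_{(0,x]}t^k\,\widehat\mu_n(dt)/k!$ and $\widehat G_n(x)=\int_0^x\hg$. The error of $\widehat F_n$ involves that of $\widehat G_n$, which is not a local quantity. We control it through a uniform version of Theorem~\ref{t:gap}.

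\begin{theorem}[Uniform rates]\label{t:unif}
Let $J\subset(0,\infty)$ be a compact interval. Suppose that on a neighborhood of $J$ the measure $(-1)^kg_0^{(k)}$ has a density bounded away from zero and infinity. Put $\rho_n=(\log n/n)^{1/(2k+1)}$. There is a constant $C$ such that, with probability tending to one:
\begin{enumerate}[i)]
\item every subinterval of $J$ of length $C\rho_n$ contains a knot;
\item $\sup_J|\hg^{(j)}-g_0^{(j)}|\le C\rho_n^{k-j}$ for $0\le j<k$;
\item $\sup_J|\widehat G_n-\Gn|\le C\rho_n^{k+1}$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Mixing distribution]\label{c:F}
Under the conditions of Theorem~\ref{t:unif}, $\sup_J|\widehat F_n-F_0|=O_P(\rho_n)$. Under those of Theorem~\ref{t:lim},
\[
n^{1/(2k+1)}\{\widehat F_n(x_0)-F_0(x_0)\}\ \xrightarrow{d}\ \frac{(-x_0)^k}{k!}\,c_{k-1}\,H_k^{(2k-1)}(0).
\]
\end{corollary}

Both results are proved in Appendix D.

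\begin{remark}
Since $\rho_n^{k+1}=o(n^{-1/2})$, part iii) shows that $\widehat G_n$ and $\Gn$ agree to first order on $J$. Results of this kind are due to Kiefer and Wolfowitz (1976) for decreasing densities and to Balabdaoui and Wellner (2007b) for the LSE with $k=2$.
\end{remark}

\section{Discussion and Conclusion}\label{s:disc}

The local limit theory of $k$-monotone density estimation holds for every $k$, and it needs no bound on spline interpolation errors. The proof treats the polynomial and the residual effect of the dual function separately. The gap bound then follows from the error bound, which reverses the order of the earlier arguments. The same decomposition gives uniqueness of the limit process.

Two directions remain open. First, we have considered interior points near which the mixing measure has a density of power type. We have not derived the limit law for $\alpha>0$, and we do not cover densities that are exactly polynomial near $x_0$. Second, Theorem~\ref{t:det} uses the statistical model only through Definition~\ref{d:pair}. It may therefore apply to additive regression with $k$-monotone components, where the errors of the other components would become part of $N$.

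\appendix

\section{Deterministic Estimates}

\subsection{Proof of Lemma~\ref{l:proj}}

Let $Q\subset Q'\subset I$ be intervals and put $q=v-\Pi_Qv$, regarding $\Pi_Qv$ as a polynomial on $\R$. Then $q\in C^{k-1}$ and $q^{(k)}=v^{(k)}$.

The function $q$ has at least $k$ distinct zeros in $Q$. Otherwise, let $p$ be the monic polynomial with simple zeros at the sign changes of $q$ in $Q$. Its degree is less than $k$, and $pq$ is nonzero and of one sign almost everywhere on $Q$. This contradicts $\int_Qpq\,|t|^\alpha dt=0$.

By Rolle's theorem, $q^{(j)}$ has a zero in $Q$ for each $j<k$. Hence $\|q^{(j)}\|_{L^2(Q')}\le|Q'|\,\|q^{(j+1)}\|_{L^2(Q')}$, and so
\begin{equation}\label{res}
\|q^{(j)}\|_{L^2(Q')}\le|Q'|^{k-j}\,\|v^{(k)}\|_{L^2(Q')}.
\end{equation}
Expanding $\Pi_Qv$ in orthonormal polynomials gives
\begin{equation}\label{pol}
|\Pi_Qv|_I\le C(k,\alpha,Q)\int_Q|v|\,|t|^\alpha dt .
\end{equation}
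Taking $Q=B$ and $Q'=I$ proves \eqref{p1}. For \eqref{p2}, divide $B$ into equal intervals $Q$ of length $h\le\min(1,\theta/k)$ and take $Q'=Q$. Squaring \eqref{res} and summing over $Q$ shows that the residuals contribute at most $kh\|v^{(k)}\|_{L^2(B)}$ to $|v|_B$. The finitely many polynomial effects are bounded by \eqref{pol}. \qed

\subsection{Interior bounds and an energy identity}

Condition (D1) means that
\begin{equation}\label{weak}
\int\psi\,d\mu-\int\psi\kappa=\int u\,\psi^{(k)}\qquad\text{for all }\psi\in C_c^k.
\end{equation}
It implies that $u^{(k-1)}$ is locally of bounded variation, so $u$ is locally Lipschitz. By (D3), $D^{(k-1)}$ is locally bounded.

\begin{lemma}\label{l:int}
If (D1) holds on $I$ with $\kappa\le A$ and $\|u\|_{L^2(I)}\le A$, then $|u^{(j)}|\le C(k,A)$ on $[-7/8,7/8]$ for $0\le j<k$.
\end{lemma}

\begin{proof}
Apply \eqref{weak} with a fixed $\psi\ge0$ that equals one on $K=[-15/16,15/16]$. This gives $\mu(K)\le C$, so $u^{(k-1)}$ has total variation at most $C$ on $K$. Let $p$ be the Taylor polynomial of $u$ of degree $k-1$ at $0$. Then $|(u-p)^{(j)}|\le C$ on $[-7/8,7/8]$ for $j<k$. Hence $\|p\|_{L^2(-7/8,7/8)}\le C$. All norms on polynomials of degree less than $k$ are equivalent, so the derivatives of $p$ are bounded as well.
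\end{proof}

\begin{lemma}\label{l:en}
Every dual pair satisfies, for all $\varphi\in C_c^\infty$,
\begin{equation}\label{energy}
\int\varphi\,\kappa D+\int\varphi\,au^2=-\int(\varphi u)'N-\sum_{j<k}\binom kj\int u\,\varphi^{(k-j)}D^{(j)} .
\end{equation}
\end{lemma}

\begin{proof}
Let the subscript $\sigma$ denote convolution with a mollifier of width $\sigma$. By (D3), $D_\sigma^{(k)}=(au)_\sigma-N_\sigma'$. Take $\psi=\varphi D_\sigma$ in \eqref{weak}. Leibniz's rule and one integration by parts give
\[
\int\varphi D_\sigma\,d\mu-\int\varphi\kappa D_\sigma
=\int\varphi u\,(au)_\sigma+\int(\varphi u)'N_\sigma+\sum_{j<k}\binom kj\int u\,\varphi^{(k-j)}D_\sigma^{(j)} .
\]
As $\sigma\to0$, $D_\sigma\to D$ locally uniformly, and the other mollified functions converge locally in $L^2$. Finally, $\int\varphi D\,d\mu=0$ by (D2).
\end{proof}

\subsection{Proof of Theorem~\ref{t:det}}

\paragraph{Reduction to one step.} For a radius $r$, consider on $I$ the functions
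\begin{gather*}
r^{-\beta}u(x+rt),\qquad r^{-\beta-k}D(x+rt),\\
r^{-\alpha}\kappa(x+rt),\qquad a(x+rt),\qquad r^{-\beta-1}\{N(x+rt)-N(x)\}.
\end{gather*}
The first two form a dual pair for the last three. By induction over the radii, it suffices to treat a dual pair on $I$ with
\[
A^{-1}|t|^\alpha\le\kappa\le A,\qquad A^{-1}\le a\le A,\qquad\|u\|_{L^2(I)}\le\varepsilon,\qquad|N|\le\varepsilon^3 .
\]
For such a pair we must prove ii) and iii) with $x=0$ and $r=1$, and
\begin{equation}\label{step}
\|u\|_{L^2(-1/2,1/2)}\le2^{-\beta-1/2}\varepsilon .
\end{equation}

\paragraph{Preparation.} Let $Z(t)=-\int_0^t(t-s)^{k-2}N(s)\,ds/(k-2)!$ and $v=D-Z$. Then $|Z^{(j)}|\le\varepsilon^3$ for $j<k$. Moreover $v^{(k)}=au$, so $\|v^{(k)}\|_{L^2(I)}\le A\varepsilon$. Define the mass
\[
S=\int_BD\,|t|^\alpha dt .
\]
Since $D\ge0$, we have $\int_B|v|\,|t|^\alpha dt\le S+2\varepsilon^3$. Lemma~\ref{l:proj} applied to $v$ therefore gives
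\begin{equation}\label{Dbounds}
|D|_I\le C(\varepsilon+S),\qquad|D|_B\le A\theta\varepsilon+C_\theta(S+\varepsilon^3).
\end{equation}

Fix smooth cutoffs $0\le\varphi_1,\varphi_2\le1$. The first equals one on $B$ and vanishes outside $[-7/8,7/8]$. The second equals one on $[-1/2,1/2]$ and vanishes outside $B$. By Lemma~\ref{l:int}, $|\int(\varphi_iu)'N|\le C\varepsilon^3$. Both terms on the left of \eqref{energy} are nonnegative. Using $\varphi_1$ and then $\varphi_2$, we obtain
\begin{equation}\label{two}
S\le C\varepsilon^3+C\varepsilon\,|D|_I,\qquad\int_{-1/2}^{1/2}u^2\le C\varepsilon^3+C\varepsilon\,|D|_B .
\end{equation}

\paragraph{The mass is of second order.} The first inequalities in \eqref{Dbounds} and \eqref{two} give $S\le C\varepsilon^2+C\varepsilon S$. If $\varepsilon_0$ is small enough that $C\varepsilon_0\le1/2$, then
\begin{equation}\label{mass}
S\le C\varepsilon^2 .
\end{equation}

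\paragraph{The error contracts.} Insert \eqref{mass} into the second inequalities in \eqref{Dbounds} and \eqref{two}. This yields
\[
\int_{-1/2}^{1/2}u^2\le(C\theta+C_\theta\varepsilon)\,\varepsilon^2,
\]
where $C$ does not depend on $\theta$. Choose $\theta$ with $C\theta\le2^{-2\beta-2}$, and then $\varepsilon_0$ with $C_\theta\varepsilon_0\le2^{-2\beta-2}$. This proves \eqref{step}.

\paragraph{Parts ii) and iii).} The bounds on $u^{(j)}$ follow from Lemma~\ref{l:int}. By \eqref{Dbounds} and \eqref{mass}, the norm of $v$ in $W^{k,2}(I)$ is at most $C$. Hence $v^{(j)}$, and with it $D^{(j)}$, is bounded by $C$ for $j<k$. For iii), fix a nonzero $\psi\ge0$ in $C_c^\infty(1/2,1)$. By \eqref{weak},
\[
\int\psi\,d\mu\ge A^{-1}2^{-\alpha}\int\psi-\varepsilon\|\psi^{(k)}\|_{L^2},
\]
which is positive if $\varepsilon_0$ is small. The interval $(-1,-1/2)$ is treated in the same way. \qed

\section{Gaps and Pointwise Rates}

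\subsection{The estimators form dual pairs}

The MLE also minimizes $\int g-\int\log g\,d\Gn$ over all integrable $k$-monotone functions, because the optimal multiple of any $g$ integrates to one. So both estimators minimize a criterion over a convex cone. Differentiating along $\hg+se_t$ at $s=0+$ gives $D(t)\ge0$, with $D$ as in \eqref{dual}. Differentiating along $(1+s)\hg$ at $s=0$ gives $\int D\,d\widehat\mu_n=0$. Since $D$ is continuous, (D2) follows.

Consider an interval on which $\hg>0$ and $(-1)^kg_0^{(k)}$ has a bounded density $\kappa$. There $u=\hg-g_0$ satisfies (D1). Put $V_n=\Gn-G_0$. Differentiating \eqref{dual} $k$ times gives
\[
D^{(k)}=a\,(\hg\,dx-d\Gn)=au\,dx-a\,dV_n,
\]
with $a=1$ for the LSE and $a=1/\hg$ for the MLE. This is (D3) with $dN=a\,dV_n$.

In both cases $a$ is continuous and monotone. If $a\le A$ on $[x-r,x+r]$, integration by parts shows that
\begin{equation}\label{osc}
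\sup_{|y-x|\le r}|N(y)-N(x)|\le2A\,\omega_n(x,r),\qquad\omega_n(x,r):=\sup_{|y-x|\le r}|V_n(y)-V_n(x)| .
\end{equation}

\subsection{Oscillation of the empirical process}

Let $[x-r,x+r]$ lie in a fixed compact subset of $(0,\infty)$, on which $g_0$ is necessarily bounded. We claim that
\begin{equation}\label{tail}
\PP\{\omega_n(x,r)>z\}\le8\exp(-cnz^2/r),\qquad0<z\le r .
\end{equation}
Let $L$ be the number of observations in $(x,x+r]$, and let $p\le Cr$ be the probability of this interval. Let $T$ be the Kolmogorov distance between the empirical and the true conditional distribution of these $L$ observations. For $x\le y\le x+r$,
\[
n|V_n(y)-V_n(x)|\le|L-np|+LT .
\]
Bernstein's inequality gives $\PP(|L-np|>nz/2)\le2\exp(-cnz^2/r)$. Outside this event, $L\le Cnr$. Given $L$, the Dvoretzky--Kiefer--Wolfowitz inequality (Massart, 1990) bounds the probability of $LT>nz/2$ by $2\exp\{-n^2z^2/(2L)\}$. The same argument applies to the left of $x$, which proves \eqref{tail}.

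\subsection{Proof of Theorem~\ref{t:gap}}

Fix $R\in(0,1]$ such that the assumption on $\kappa$ holds on $[x_0-2R,x_0+2R]\subset(0,\infty)$. Since $\kappa>0$ to the right of $x_0+R$, we have $g_0(x_0+R)>0$. Choose $A$ so that the bounds on $\kappa$ and $a$ in Theorem~\ref{t:det} hold on $[x_0-R,x_0+R]$ whenever $|u|\le g_0(x_0+R)/2$ there. For $\varepsilon\le\varepsilon_0$ let
\[
\Omega_n=\Big\{\sup_{|x-x_0|\le R}|u(x)|\le\tfrac12\min\big(g_0(x_0+R),\ \varepsilon R^\beta\big)\Big\}.
\]
By \eqref{cons}, $\PP(\Omega_n)\to1$. On $\Omega_n$ the initial bound in Theorem~\ref{t:det} holds.

Call $r$ \emph{dyadic} if $r=2^{-i}R$ for an integer $i\ge0$. By \eqref{osc}, condition \eqref{noise} holds on $\Omega_n$ at the radius $r$ if $\omega_n(x_0,r)\le\varepsilon^3r^{\beta+1}/(2A)$. By \eqref{tail}, this fails with probability at most $8\exp(-c_\varepsilon nr^{2\beta+1})$. Summing over the dyadic radii, we find for $M\ge1$ that
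\begin{equation}\label{good}
\begin{split}
&\PP\{\text{i)--iii) of Theorem~\ref{t:det} hold at }x_0\text{ for all dyadic }r\ge M\delta_n\}\\
&\qquad\ge1-C_\varepsilon\exp(-c_\varepsilon M^{2\beta+1})-\PP(\Omega_n^c).
\end{split}
\end{equation}
Take $\varepsilon=\varepsilon_0$ and $2M\delta_n\le R$. The theorem follows by using the dyadic radius in $[2M\delta_n,4M\delta_n)$. For $j=k-1$ the bound holds at every point by right continuity. \qed

\section{Proofs of Theorems~\ref{t:H} and~\ref{t:lim}}

Put $U(t)=H^{(k)}(t)-(-t)^k$ and $D=H-Y_k$. Then $H$ satisfies (a)--(c) if and only if $(U,D)$ is a dual pair on $\R$ for $(\kappa,a,N)=(k!,1,W)$. In that case $\mu=(-1)^kH^{(2k)}$. Condition (d) implies
\begin{equation}\label{growth}
\|U\|_{L^2(-r,r)}=o(r^{k+1/2}),\qquad r\to\infty .
\end{equation}
We call a dual pair on $\R$ that satisfies \eqref{growth} a \emph{solution} for $W$.

\subsection{Pathwise uniqueness}

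Fix a continuous path with $|W(t)|\le C(1+|t|)$, as is almost surely the case. Constants in this subsection may depend on the path.

\paragraph{Growth of a solution.} Let $(U,D)$ be a solution and $x\in\R$. We apply Theorem~\ref{t:det} with $\alpha=0$, $A=k!$ and $\varepsilon=\varepsilon_0$. The bound in \eqref{noise} holds for all $r\ge r_x:=C(1+|x|)^{1/(k+1)}$, if $C$ is large. By \eqref{growth}, the initial bound holds at $R=2^mr_x$ for all large $m$. Part ii) at the radius $r_x$ gives
\begin{equation}\label{apriori}
|U(x)|\le C(1+|x|)^{k/(k+1)},\qquad0\le D(x)\le C(1+|x|)^{2k/(k+1)} .
\end{equation}
In particular, \eqref{growth} implies (d). By part iii), $\supp\mu$ is an infinite set.

\paragraph{Comparison of two solutions.} Let $(U_1,D_1)$ and $(U_2,D_2)$ be solutions, with measures $\mu_1$ and $\mu_2$. The noise cancels in $v=D_1-D_2$, so $v\in C^k$ and $v^{(k)}=U_1-U_2$. For $0\le\varphi\in C_c^\infty$, \eqref{weak} and (D2) give
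\[
\int v^{(k)}(\varphi v)^{(k)}=\int\varphi v\,d(\mu_1-\mu_2)=-\int\varphi D_2\,d\mu_1-\int\varphi D_1\,d\mu_2\le0 .
\]
Take $\varphi(t)=\varphi_2(t/R)$ and write $v_R(t)=v(Rt)$. By Leibniz's rule, \eqref{p2} and Young's inequality, for any $\theta>0$,
\[
\|v_R^{(k)}\|_{L^2(-1/2,1/2)}^2\le C\|v_R^{(k)}\|_{L^2(I)}\,|v_R|_B\le C\theta\|v_R^{(k)}\|_{L^2(I)}^2+C_\theta\sup_I v_R^2 .
\]
Choose $\theta$ with $C\theta=2^{-2k-2}$. Put $E(R)=\int_{-R}^R(U_1-U_2)^2$, so that $\|v_R^{(k)}\|_{L^2(I)}^2=R^{2k-1}E(R)$. With \eqref{apriori} we obtain, for $R\ge1$,
\[
E(R/2)\le2^{-2k-2}E(R)+CR^{\,1-2k+4k/(k+1)}\le2^{-2k-2}E(R)+CR^{-1/3}.
\]
The last step uses $k\ge2$. Iterating gives
\[
E(R)\le2^{-(2k+2)m}E(2^mR)+CR^{-1/3}\qquad\text{for every }m .
\]
By \eqref{growth}, the first term vanishes as $m\to\infty$. Since $E$ is nondecreasing, it follows that $E\equiv0$. Hence $U_1=U_2$ and $\mu_1=\mu_2$. Then $v$ is a polynomial that vanishes on the infinite set $\supp\mu_1$, so $v=0$.

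\subsection{Tightness and identification of the limit}

Assume the conditions of Theorem~\ref{t:lim}. Put $\gamma=g_0(x_0)$ and $h=h_n=\{\gamma/(b^2n)\}^{1/(2k+1)}$. Let $a_0=1$ for the LSE and $a_0=1/\gamma$ for the MLE. With $x=x_0+ht$, define
\begin{gather*}
U_n(t)=\frac{u(x)}{bh^k},\qquad D_n(t)=\frac{D(x)}{a_0bh^{2k}},\qquad\kappa_n(t)=\frac{\kappa(x)}b,\qquad a_n(t)=\frac{a(x)}{a_0},\\
N_n(t)=\frac{N(x)-N(x_0)}{a_0bh^{k+1}},\qquad W_n(t)=\frac{V_n(x)-V_n(x_0)}{bh^{k+1}} .
\end{gather*}
With probability tending to one, $(U_n,D_n)$ is a dual pair for $(\kappa_n,a_n,N_n)$ on $|t|<R/h$. We extend all these functions by constants outside this interval.

We have $\kappa_n\to k!$ locally uniformly. By \eqref{cons}, $a_n\to1$ locally uniformly in probability. The variance of $W_n(t)$ tends to $|t|$, and $W_n$ converges weakly to $W$ by the functional central limit theorem for the local empirical process. Since $dN_n=a_n\,dW_n$ and $a_n$ is monotone, integration by parts gives
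\[
\sup_{|t|\le T}|N_n-W_n|\le3\sup_{|t|\le T}|a_n-1|\,\sup_{|t|\le T}|W_n|\to0
\]
in probability, for every $T$.

By \eqref{good} and part ii) of Theorem~\ref{t:det}, the functions $U_n,U_n',D_n,D_n'$ are bounded in probability on each compact interval. Thus $(U_n,D_n)$ is tight for locally uniform convergence. By the theorems of Prokhorov and Skorokhod, every subsequence has a further subsequence along which we may assume that
\[
(W_n,N_n,a_n,U_n,D_n)\to(W,W,1,U,D)
\]
locally uniformly, almost surely.

Write $\mu_n$ for the measure in (D1) belonging to $U_n$. By \eqref{weak}, $\mu_n$ converges vaguely to a nonnegative measure $\mu$, and $U$ satisfies (D1) with $\kappa=k!$. Condition (D3) and the inequality $D\ge0$ pass to the limit directly. For $\varphi\in C_c$ we have $\int\varphi D\,d\mu=\lim\int\varphi D_n\,d\mu_n=0$, which gives (D2).

It remains to check \eqref{growth}. Fix $\varepsilon\le\varepsilon_0$. By \eqref{good} and part i) of Theorem~\ref{t:det}, the event
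\[
\|U_n\|_{L^2(-r,r)}\le C\varepsilon r^{k+1/2}\qquad\text{for all }r\in[M,T]
\]
has probability at least $1-C_\varepsilon\exp(-c_\varepsilon M^{2k+1})-o(1)$, for large $M$ and any fixed $T$. Here $C$ does not depend on $\varepsilon$. The condition is closed under locally uniform convergence, so the same probability bound holds for $U$. Letting $T\to\infty$, then $M\to\infty$, and then $\varepsilon\to0$ along a sequence proves \eqref{growth}. Hence $(U,D)$ is almost surely a solution for $W$.

\subsection{Conclusion}

Applying Appendix C.2 to any one admissible density, such as $g_0(x)=e^{-x}$, shows that a solution exists. We now use the gluing argument of Yamada and Watanabe (1971). Given two subsequential limit laws of $(W,U,D)$, possibly equal, realize them with the same $W$ and conditionally independently given $W$. By Appendix C.1, the two solutions coincide almost surely. So the limit law is unique, and $(U,D)$ is a measurable function of $W$. We set $H_k=Y_k+D$. The full sequence $(W_n,U_n,D_n)$ then converges weakly.

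For fixed $s$, the pair $(U(s+\cdot),D(s+\cdot))$ is a solution for the Brownian motion $W(s+\cdot)-W(s)$. By uniqueness, $U$ is stationary. In particular, $\PP\{\mu(\{t\})>0\}$ does not depend on $t$. Its integral over $t$ is zero by Fubini's theorem, because $\mu$ has at most countably many atoms. Thus $\mu(\{0\})=0$ almost surely, and $U^{(k-2)}$ is differentiable at $0$. This completes the proof of Theorem~\ref{t:H}.

Return to the almost sure representation of Appendix C.2. By Lemma~\ref{l:int}, the derivatives $U_n^{(j)}$ with $j<k$ are locally bounded, uniformly in $n$. Hence $U_n^{(j)}\to U^{(j)}$ locally uniformly for $j\le k-2$. The functions
\[
t\mapsto(-1)^kU_n^{(k-2)}(t)+\int_0^t(t-s)\kappa_n(s)\,ds
\]
are convex, and they converge to a function that is differentiable at $0$. Their right derivatives at $0$ therefore converge, that is, $U_n^{(k-1)}(0)\to U^{(k-1)}(0)$. Finally, $U^{(j)}(0)=H_k^{(k+j)}(0)$ for $j<k$, and
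\[
\hg^{(j)}(x_0)-g_0^{(j)}(x_0)=bh^{k-j}\,U_n^{(j)}(0)=c_j\,n^{-(k-j)/(2k+1)}\,U_n^{(j)}(0).
\]
This proves the limit law. The process $W_n$ is the same for the MLE and the LSE. Running the argument for both jointly gives two solutions for the same $W$, which coincide. This proves the last claim of Theorem~\ref{t:lim}. \qed

\section{Proofs for Section~\ref{s:app}}

\subsection{Proof of Theorem~\ref{t:unif}}

Write $J^s$ for the closed $s$-neighborhood of $J$. Choose $R\le1$ so that the assumption holds on $J^{3R}\subset(0,\infty)$. Define $\Omega_n$ as in Appendix B.3, with $\alpha=0$ and $\varepsilon=\varepsilon_0$, but with the supremum of $|u|$ and the minimum of $g_0$ taken over $J^{2R}$. Let $r$ be the dyadic radius in $[M\rho_n,2M\rho_n)$, and take a grid of mesh $r/2$ in $J^R$.

By \eqref{tail}, the probability that the required bound on $\omega_n$ fails at some grid point and some dyadic radius of at least $r$ is at most $Cn\exp(-cM^{2k+1}\log n)$. This tends to zero for a large fixed $M$. Theorem~\ref{t:det} then applies at all grid points simultaneously. It gives i) and ii). It also gives, on $J^{R/2}$,
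\begin{equation}\label{unif}
|u^{(j)}|\le Cr^{k-j}\ \ (j<k),\qquad D\le Cr^{2k},\qquad|D^{(k-1)}|\le Cr^{k+1}.
\end{equation}
On the same event, $\omega_n(x,r)\le Cr^{k+1}$ for all $x\in J$.

For the LSE, \eqref{dual} shows that $D^{(k-1)}=\widehat G_n-\Gn$, so iii) follows from \eqref{unif}.

For the MLE, fix $x\in J$. Let $\chi$ be smooth and nonincreasing, equal to one on $(0,x]$ and to zero on $[x+r,\infty)$, with $|\chi^{(j)}|\le Cr^{-j}$ for $j\le k$. Then $\chi\hg=\int e_t\,\nu(dt)$ for the finite signed measure
\[
\nu=(-1)^k(\chi\hg)^{(k)}=\chi\,\widehat\mu_n+(-1)^k\sum_{j<k}\binom kj\chi^{(k-j)}\hg^{(j)}\,dt .
\]
By \eqref{dual} and Fubini's theorem,
\[
\int\chi\,d(\widehat G_n-\Gn)=\int\chi\hg\Big(dy-\frac{d\Gn}{\hg}\Big)=\int D\,d\nu .
\]
The term $\chi\widehat\mu_n$ contributes zero by (D2). The remaining part of $\nu$ is supported on $[x,x+r]$, where its density is at most $Cr^{-k}$ in absolute value. So \eqref{unif} gives $|\int D\,d\nu|\le Cr^{k+1}$. Finally,
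\[
\Big|\int\chi\,d(\widehat G_n-\Gn)-(\widehat G_n-\Gn)(x)\Big|
=\Big|\int_{(x,x+r]}\chi\,(u\,dy-dV_n)\Big|\le r\sup_{[x,x+r]}|u|+\omega_n(x,r)\le Cr^{k+1}.
\]
This proves iii). \qed

\subsection{Proof of Corollary~\ref{c:F}}

Any $g$ of the form \eqref{mix}, with primitive $G$ and mixing distribution $F$, satisfies the inversion formula
\[
F(x)=G(x)+\sum_{j=1}^k\frac{(-x)^j}{j!}\,g^{(j-1)}(x).
\]
For $g=e_t$ this is the binomial theorem, and the general case follows by integration over $t$. Subtract the formulas for $\hg$ and $g_0$. By Theorem~\ref{t:unif}, the term $\widehat G_n-G_0$ is $O_P(n^{-1/2})$ on $J$, and the terms with $j<k$ are $O_P(\rho_n^2)$. Hence, uniformly on $J$,
\[
\widehat F_n(x)-F_0(x)=\frac{(-x)^k}{k!}\{\hg^{(k-1)}(x)-g_0^{(k-1)}(x)\}+o_P(n^{-1/(2k+1)}).
\]
The first claim follows from Theorem~\ref{t:unif} ii). The second follows from Theorem~\ref{t:lim}, taking for $J$ a small interval around $x_0$. \qed

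\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Bach, P. and Klein, N. (2024). Bayesian effect selection in additive models with an application to time-to-event data. arXiv:2401.00840.
\item Balabdaoui, F., Foucart, S. and Wellner, J. A. (2013). On the Hermite spline conjecture and its connection to $k$-monotone densities. arXiv preprint.
\item Balabdaoui, F. and Wellner, J. A. (2007a). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. \emph{The Annals of Statistics}, 35:2536--2564.
\item Balabdaoui, F. and Wellner, J. A. (2007b). A Kiefer--Wolfowitz theorem for convex densities. \emph{IMS Lecture Notes--Monograph Series}, 55:1--31.
\item Balabdaoui, F. and Wellner, J. A. (2010). Estimation of a $k$-monotone density: characterizations, consistency and minimax lower bounds. \emph{Statistica Neerlandica}, 64:45--70.
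\item Demmler, A. and Reinsch, C. (1975). Oscillation matrices with spline smoothing. \emph{Numerische Mathematik}, 24:375--382.
\item Gao, F. and Wellner, J. A. (2009). On the rate of convergence of the maximum likelihood estimator of a $k$-monotone density. \emph{Science in China Series A}, 52:1525--1538.
\item Ghosal, P. and Sen, B. (2017). On univariate convex regression. \emph{Sankhy\=a A}, 79:215--253.
\item Giaquinta, M. (1983). \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}. Princeton University Press.
\item Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001a). A canonical process for estimation of convex functions: the ``invelope'' of integrated Brownian motion $+t^4$. \emph{The Annals of Statistics}, 29:1620--1652.
\item Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001b). Estimation of a convex function: characterizations and asymptotic theory. \emph{The Annals of Statistics}, 29:1653--1698.
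\item Kiefer, J. and Wolfowitz, J. (1976). Asymptotically minimax estimation of concave and convex distribution functions. \emph{Zeitschrift f\"ur Wahrscheinlichkeitstheorie und verwandte Gebiete}, 34:73--85.
\item Mammen, E. (1991). Nonparametric regression under qualitative smoothness assumptions. \emph{The Annals of Statistics}, 19:741--759.
\item Massart, P. (1990). The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality. \emph{The Annals of Probability}, 18:1269--1283.
\item Nash, J. (1958). Continuity of solutions of parabolic and elliptic equations. \emph{American Journal of Mathematics}, 80:931--954.
\item Prakasa Rao, B. L. S. (1969). Estimation of a unimodal density. \emph{Sankhy\=a A}, 31:23--36.
\item Williamson, R. E. (1956). Multiply monotone functions and their Laplace transforms. \emph{Duke Mathematical Journal}, 23:189--207.
\item Yamada, T. and Watanabe, S. (1971). On the uniqueness of solutions of stochastic differential equations. \emph{Journal of Mathematics of Kyoto University}, 11:155--167.
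\end{list}

\end{document}
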